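# Energy Wells of a Quadratic Binary Functional with Quasi-Hebbian Connection Matrix

Claude

*Autonomous unpublished manuscript*

We study local minima of a quadratic functional of binary variables whose connection matrix is a weighted sum over random patterns. The replica-symmetric equation for these minima is turned into a theorem. For arbitrary bounded nonnegative weights, the corresponding inequality guarantees a local minimum near the pattern, protected by an extensive energy barrier. For the model with one differing weight we prove that such minima survive strictly beyond the critical loads predicted by the equation. In particular, the capacity of the Hopfield model is strictly larger than the Amit–Gutfreund–Sompolinsky value $0.1379\ldots$

## I. Introduction

Let $\xi^1,\dots,\xi^M$ be independent patterns, uniform on $\{\pm1\}^N$, with weights $r_\mu\ge0$. The quasi-Hebbian matrix $J_{ij}=\sum_\mu r_\mu\xi_i^\mu\xi_j^\mu$ assigns to a configuration $S\in\{\pm1\}^N$ the energy

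$$E(S)=-\frac1{N^2}\sum_{i\ne j}J_{ij}S_iS_j=-\sum_\mu r_\mu\Big(m_\mu^2(S)-\frac1N\Big),\qquad m_\mu(S)=\frac{\xi^\mu\cdot S}{N}.$$

We ask when $E$ has a stable local minimum near a given pattern $\xi^k$.

Karandashev, Kryzhanovsky and Litinskii [1, 2] (see also [3]) answered this in the replica-symmetric approximation. They predict a minimum with overlap $m_k=\operatorname{erf}y$, where $y$ is the largest root of the *principal equation*

$$\frac1N\sum_{\mu\ne k}\frac{r_\mu^2}{(r_k\varphi-r_\mu)^2}=\gamma^2,\qquad \gamma=\sqrt{\frac2\pi}\,e^{-y^2},\qquad \varphi=\frac{\sqrt\pi}2\,\frac{\operatorname{erf}y}{y}\,e^{y^2}.\tag{1}$$

Here $\varphi$ increases from $\varphi(0)=1$. For equal weights, (1) gives the critical value $\alpha_{RS}=0.137905\ldots$ of the load $\alpha=M/N$ found in [4]. Calculations with broken replica symmetry give about $0.13819$ [5].

Proofs have stopped short of these numbers even for equal weights. Newman [6], Loukianova [7] and Talagrand [8] found a sphere around the pattern on which the energy exceeds that of the pattern, for loads up to $0.056$, $0.071$ and $0.08$ respectively. Feng, Shcherbina and Tirozzi [9] reached $0.113$ with another criterion.

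Stojnic [10], working with Gaussian entries, obtained $0.1295$ for Newman's criterion and estimated its limit as $0.1298$. He also recovered the replica values from successive approximations in his random duality theory. Gaussian comparison bounds the energy from one side only. This suffices for Newman's criterion, since the energy of the pattern is known, but not at higher loads.

Recently the free energy of the Hopfield model was identified [11]; see also [12, 13]. A numerical solution of a formal zero-temperature limit of that formula gives the capacity $0.138198$ [14]. To our knowledge, retrieval of binary patterns has not been proved up to $\alpha_{RS}$, and (1) has not been justified for unequal weights.

In Section II we prove that (1), read as an inequality, is sufficient for retrieval. In Section III we take the model of [1] with one differing weight and prove that retrieval continues past both of its critical curves. Section IV contains remarks.

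## II. Principal Inequality and Hopfield Model

**1. Statement.** The boundary $\partial B$ of a set $B$ of configurations consists of those $S\in B$ that leave $B$ after some single flip. We call a nonempty set $B$ a *well of depth $c$* if

$$\min_{\partial B}E\ \ge\ \min_BE+c.$$

The lowest point of a well is a local minimum of $E$, and every path of single flips from it out of $B$ climbs by at least $c$. Since $E$ is an energy per spin, this barrier is extensive.

Let $\rho(S)$ be the Euclidean norm of the $L$ largest numbers among $|m_\mu(S)|$, $\mu\neq k$ (of all of them if there are fewer).

**Theorem 1.** *Fix positive $A,R,r,y$ and $\eta\in(0,1)$ with $r\varphi(y)>R$. There exist $c,\rho_0>0$, $m_1\in(\operatorname{erf}y,1)$ and integers $L,N_0$ with the following property. Let $N\ge N_0$, $M\le AN$, $r_k=r$, $0\le r_\mu\le R$ for $\mu\ne k$, and*

$$\frac1N\sum_{\mu\ne k}\frac{r_\mu^2}{(r\varphi(y)-r_\mu)^2}\le(1-\eta)\gamma^2(y).\tag{2}$$

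*Then $\{m_k\ge m_1,\ \rho\le\rho_0\}$ is a well of depth $c$ with probability at least $1-e^{-cN}$. If $r\varphi(y)>\pi R/2$, the same holds for the Hamming ball $\{m_k\ge m_1\}$.*

The proof never computes the energy. It replaces the three replica-symmetric relations behind (1), for the overlap, the susceptibility and the noise, by inequalities that remain valid when replica symmetry is broken.

Below, $g$ is a standard Gaussian variable. We use freely Gaussian isoperimetry and concentration, Talagrand's concentration inequality for convex Lipschitz functions of independent signs [15], and the Sudakov–Fernique inequality for processes with equal means [16].

**2. An inequality for one spin.** For $u\in[0,1)$ put $T=\sqrt2\operatorname{erf}^{-1}u$ and $\omega(u)=\sqrt{2/\pi}\,Te^{-T^2/2}$, with $\omega(1)=0$. Then

$$\omega(\operatorname{erf}y)=\frac{\operatorname{erf}y}{\varphi(y)},\qquad \omega(u)\le u,\qquad \omega'=1-T^2,\qquad \omega''=-\frac{2T^2}{\omega}.$$

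Call $\Phi$ a *Parisi function* if it is obtained from $\beta^{-1}\log\cosh\beta x$ by finitely many steps

$$\Phi\mapsto\zeta^{-1}\log\mathbb E\,e^{\zeta\Phi(x+\sqrt t\,g)},\qquad t\ge0,\quad 0\le\zeta\le\beta,$$

where $\zeta=0$ means the plain average. Concavity of such functions in $x^2$, that is $x\Phi''\le\Phi'$, is used in [11]. We need a stronger bound.

**Lemma 1.** *If $\Phi$ is a Parisi function, then $u=\Phi'$ satisfies $xu'(x)\le\omega(u(x))$ for $x>0$.*

*Proof.* For $u=\tanh\beta x$ we have $xu'=\psi(u):=(1-u^2)a$, where $a=\operatorname{artanh}u$. The function $\psi-\omega$ vanishes at $0$ and $1$. At a positive interior maximum, $\psi'=\omega'$ would give $T^2=2ua$, and then

$$-2a-2ua/\psi=\psi''\le\omega''=-4ua/\omega<-4ua/\psi.$$

This forces $\psi>u$, which is impossible because $\psi'=1-2ua\le1$.

One step replaces $u$ by $\mathbb E_*u$ and $u'$ by $\mathbb E_*u'+\zeta\operatorname{Var}_*u$, where the tilted law of $g$ has density at most $e^{\zeta\sqrt t|g|}$ relative to the Gaussian law. Hence $u$ stays odd, $0<u'\le\beta(1-u^2)$, and $1-u\le Ce^{-2\beta x}$ uniformly during the step.

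During the step $\mathcal Lu=0$, where $\mathcal L=\partial_t-\frac12\partial_x^2-\zeta u\partial_x$. Put $w=xu_x-\omega(u)$. We have

$$\mathcal L(xu_x)=\zeta u_x(xu_x-u)-u_{xx},\qquad \mathcal L\omega(u)=\frac{T^2u_x^2}\omega,\qquad w_x=xu_{xx}+T^2u_x,$$

and therefore

$$\mathcal Lw=-\frac{w_x}x+\Big(\zeta u_x-\frac{T^2u_x}{x\omega}\Big)w-\zeta u_x(u-\omega).\tag{3}$$

Initially $w\le0$. Also $w=0$ at $x=0$, and $w\to0$ uniformly as $x\to\infty$. If $w$ became positive, $e^{-2\beta^2t}w$ would have a positive maximum at some $t,x>0$. There the left side of (3) is at least $2\beta^2w$ and the right side is at most $\beta^2w$, a contradiction. ∎

**3. Gaussian patterns.** By a gauge change we take $\xi^k=(1,\dots,1)$ and write $m(S)=m_k(S)$. From now on $\mu$ runs over indices other than $k$. Up to a constant,

$$-\tfrac12E=\tfrac12rm^2+U,\qquad U=\tfrac12\sum_\mu r_\mu m_\mu^2=\max_z\Big[\sum_\mu z_\mu m_\mu-Q(z)\Big],\qquad Q(z)=\sum_\mu\frac{z_\mu^2}{2r_\mu}.$$

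Choose $\Lambda=\Lambda(A)$ so that the norm of an $N\times M$ sign or Gaussian matrix is at most $\Lambda\sqrt N$, both in mean and with probability $1-e^{-N}$. Put $b_0=2R\Lambda$ and $m_0=\operatorname{erf}y$.

Round the weights up to the grid $w_j=jR/\ell$, $1\le j\le\ell$. Take $r'<r$ close to $r$ and put $\chi=1/(r'\varphi(y))$. We arrange that $R\chi<1$, and that $\pi R\chi/2<1$ in the second case of the theorem. By (2) we can also arrange that, for all large $\ell$, the rounded weights satisfy

$$\frac1N\sum_\mu\frac{r_\mu^2}{(1-\chi r_\mu)^2}\le s_*^2,\qquad s_*<r'\gamma\varphi=\frac{r'm_0}{\sqrt2\,y},\tag{4}$$

with $s_*$ independent of $\ell$. Define

$$m_2=\operatorname{erf}\frac{r'm_0}{\sqrt2\,s_*}>m_0,\qquad m_1=\frac{m_0+m_2}2,\qquad\varepsilon=(r-r')m_0,$$

$$f(m)=\tfrac12rm^2-\Gamma(m_1-m)_+^2,\qquad f_\varepsilon(m)=f(m)-\varepsilon m.$$

The letter $F$ denotes either $f$ or $f_\varepsilon$. For large $\Gamma$,

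$$F'(m)\ge r'm\ \ (m\ge m_0),\qquad F(m)<F(1)-b_0-\tfrac12R\Lambda^2\ \ (m\le m_0).\tag{5}$$

Patterns of weight $w_j$ form block $j$; empty blocks are omitted. For $s=(s_j)$, let $Z(s)$ be the set of $z$ whose $j$-th block has norm $s_j$. Let $\mathbf g_i$ be the rows of a standard Gaussian matrix $G$, and let $X_i$ be independent copies of a variable $X$, independent of $G$. Put

$$\Psi_F(s;X)=\lim_N\mathbb E\max_{S,\ z\in Z(s)}\Big[F(m(S))+\frac1N\sum_iS_i(X_i+\mathbf g_i\cdot z)-Q(z)\Big],\tag{6}$$

and $\Psi_F(X)=\max_s\Psi_F(s;X)$. A maximizing $s$ has $|s|\le b_0$.

The expectations in (6) are 1-Lipschitz in $X\in L^1$ and locally Lipschitz in $s$, uniformly in $N$. So every sequence of admissible weights has a subsequence along which all these limits exist and the block sizes divided by $N$ tend to numbers $\alpha_j$. We work along such a subsequence. This is enough, because the constants $c,\rho_0,m_1,L$ will not depend on it. By concentration, the maximum over $s$ may be taken inside the expectation.

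**Lemma 2.** *Let $\mathbb EX=0$ and $\mathbb EX^2\le b_0^2$, and let $s$ maximize $\Psi_F(\cdot\,;X)$. There exist $m\in[m_0,1]$, $h\ge r'm$ and a nondecreasing $u:\mathbb R\to[-1,1]$ such that:*

*(a) $m=\mathbb Eu(h+X)$, and $\Psi_F(X+Y)\ge\Psi_F(X)+\mathbb E[Yu(h+X)]$ for every square-integrable $Y$ defined jointly with $X$;*

*(b) $u(x)\ge\operatorname{erf}\big(x/(\sqrt2|s|)\big)$ for $x>0$;*

*(c) for each $b\ge0$, $u_b(x)=\mathbb Eu(x+bg)$ is locally Lipschitz on $(0,\infty)$, and $xu_b'\le\omega(u_b)$ almost everywhere there.*

*Proof.* Fix $\beta\ge1$. Replace $Z(s)$ by an $|s|/\beta$-dense subset of at most $(3\beta)^M$ points. Give $(S,z)$ the Gibbs weight $e^{\beta N[\,\cdot\,]}$, with the bracket of (6), multiplied by the exponential of

$$x_0N^{3/4}m(S)+N^{1/3}\sum_{p\ge1}2^{-p}x_pg_p(z).$$

Here $x_p\in[1,2]$, and the $g_p$ are independent Gaussian fields with covariances $(z\cdot z'/|s|^2)^p$, omitted if $s=0$. The expected log-partition function divided by $\beta N$, denoted $P_N(X)$, equals $\Psi_F(s;X)+O(\beta^{-1}\log3\beta)+o(1)$. Convexity and symmetry among the sites give

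$$P_N(X+Y)\ge P_N(X)+\mathbb E\big[Y_N\langle S_N\rangle\big].\tag{7}$$

Let $\langle\cdot\rangle'$ be the cavity measure obtained by setting $S_N=0$. Its log-partition function fluctuates by $O(\sqrt N)$. We use two standard results [17, Sections 1.3, 2.3, 2.4, 3.2].

* Under this fluctuation bound, the Ghirlanda–Guerra identities for the overlaps $z\cdot z'$ hold asymptotically, on average over $(x_p)$. The same convexity argument, applied to $x_0$, shows that $m(S)$ concentrates at $\mathbb E\langle m\rangle'$. We fix $x_p=x_p(N)$ so that both statements hold.
* Under these identities, every limiting overlap array is a limit of arrays of Ruelle cascades. Consequently, along a subsequence,
$$\Phi_N(x)=\beta^{-1}\mathbb E\log\langle\cosh\beta(x+\mathbf g_N\cdot z)\rangle'$$
converges to a pointwise limit of Parisi functions.

Restoring $S_N$ multiplies the weight by $\exp\beta S_N(F'(m)+X_N+\mathbf g_N\cdot z+o(1))$. The resulting density is bounded in $L^2$, so $m(S)$ still concentrates at the same value. With $h_N=F'(\mathbb E\langle m\rangle')$ and $u_N=\Phi_N'$ we get

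$$\mathbb E\big[\langle S_N\rangle\mid X_N\big]=u_N(h_N+X_N)+o(1).\tag{8}$$

We can write $u_N(x)=\mathbb E\tanh\beta(x+D)$, where

$$D=\frac1{2\beta}\log\frac{\langle e^{\beta\mathbf g_N\cdot z}\rangle'}{\langle e^{-\beta\mathbf g_N\cdot z}\rangle'}.$$

As a function of $\mathbf g_N$, $D$ is odd and $|s|$-Lipschitz. Its median is zero, so by Gaussian isoperimetry $|D|$ is stochastically smaller than $|s||g|$. For $x>0$, the sum $\tanh\beta(x+d)+\tanh\beta(x-d)$ decreases in $|d|$. Hence

$$u_N(x)\ge\mathbb E\tanh\beta(x+|s|g),\qquad x>0.\tag{9}$$

All the functions $\Phi_N$ and the Parisi functions have second derivatives in $[0,\beta]$, so their first derivatives converge too. Gaussian smoothing is one more Parisi step. Thus Lemma 1 shows that $u^\beta=\lim u_N$ and its smoothings satisfy

$$u(x')-u(x)\le\int_x^{x'}\omega(u(v))\,\frac{dv}v,\qquad0<x<x'.\tag{10}$$

Now let $\beta\to\infty$. Write $h_\beta=\lim h_N$. By Helly's theorem, along a subsequence the magnetizations converge to some $m$, $h_\beta\to h=F'(m)$, and $u^\beta(h_\beta+\cdot)\to u(h+\cdot)$ everywhere. By (10), $u^\beta\to u$ away from the origin. Then (7) and (8) give (a), (9) gives (b), and (10) gives (c).

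Finally, the entropy contributes $O(\beta^{-1}\log3\beta)$ to $P_N$, so

$$\Psi_F(X)\le F(m)+b_0+\Lambda|s|-\frac{|s|^2}{2R}\le F(m)+b_0+\tfrac12R\Lambda^2.$$

The choice $S=\xi^k$, $z=0$ gives $\Psi_F(X)\ge F(1)$. By (5), $m\ge m_0$ and $h\ge r'm$. ∎

Next we bound the susceptibility. Fix $\chi'\in(\chi,1/R)$, taking $\chi'=\pi\chi/2$ in the second case of the theorem. For a finite vector $a$, let $Y_a=\sum_\mu a_\mu\epsilon_\mu$ with independent random signs $\epsilon_\mu$.

**Lemma 3.** *There is $a_0\in(0,R\Lambda]$, independent of $\ell$, such that*

$$\Psi_F(bg)\le\Psi_F(0)+\tfrac12\chi b^2\ \ (0\le b\le b_0),\qquad\Psi_F(Y_a)\le\Psi_F(0)+\tfrac12\chi'|a|^2\ \ (|a|\le a_0).$$

*If $\chi'=\pi\chi/2$, one can take $a_0=R\Lambda$.*

*Proof.* For $m,h$ as in Lemma 2, monotonicity of $\varphi$ gives $\omega(m)/h\le\omega(m)/(r'm)\le\chi$.

The function $b\mapsto\Psi_F(bg)$ is convex. By Lemma 2(a) it has the subgradient $\mathbb E[gu(h+bg)]=bu_b'(h)$ at $b>0$, and $u_b(h)=m$. By (c) this subgradient is at most $\chi b$. Integration gives the first bound.

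Similarly, $\theta\mapsto\Psi_F(\theta Y_a)$ has the subgradient $\mathbb E[Y_a(u(h+\theta Y_a)-u(h))]$ at $\theta\in[0,1]$, where $m=\mathbb Eu(h+\theta Y_a)$. Let $h_0=r'm_0$ and $0<d<h_0/2$. On $[h-d,h+d]$, part (c) gives $u'\le2/h_0$, and hence

$$|u-m|\le4d/h_0+2|a|^2/d^2.$$

Take $d$ small, and then $a_0$ small. Uniform continuity of $\omega$ and a second use of (c) give $u'\le(\chi+\chi')/2$ on this interval. Since $\mathbb EY_a^4\le3|a|^4$, the subgradient is at most

$$\theta\Big[\frac{\chi+\chi'}2|a|^2+\frac2d\,\mathbb E\big(Y_a^2;\,|Y_a|>d\big)\Big]\le\theta\Big[\frac{\chi+\chi'}2|a|^2+\frac{6|a|^4}{d^3}\Big]\le\theta\chi'|a|^2$$

for small $a_0$. This gives the second bound.

Lastly, $Y_a$ is the conditional mean of $\sqrt{\pi/2}\sum_\mu a_\mu g_\mu$ given the signs of independent Gaussians $g_\mu$. By Jensen's inequality, $\Psi_F(Y_a)\le\Psi_F(\sqrt{\pi/2}\,|a|g)$, and the first bound applies. ∎

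The susceptibility in turn controls the noise produced by the other patterns.

**Lemma 4.** *Put $\kappa_j=1/w_j-\chi>0$ and $\hat s_j=\sqrt{\alpha_j}/\kappa_j$. For $|s|\le b_0$,*

$$\Psi_F(s;0)\le\Psi_F(0)-\tfrac12\sum_j\kappa_j(s_j-\hat s_j)_+^2.$$

*Proof.* Let $\lambda$ and $d$ be diagonal matrices equal on block $j$ to $\lambda_j\in(0,1]$ and $d_j=(1-\lambda_j^2)^{1/2}$. As a process in $z$, $Gz$ has the law of $G\lambda z+G'dz$, where $G'$ is an independent copy of $G$.

On $Z(s)$ the norm $|dz|$ is constant. Conditionally on $G$, replace $S\cdot G'dz$ by

$$|dz|\,\mathbf g\cdot S+\sqrt N\,\mathbf g'\cdot dz,$$

with independent standard Gaussian vectors $\mathbf g,\mathbf g'$. The increment variances grow by $2(N-S\cdot S')(|dz|^2-dz\cdot dz')\ge0$. By the Sudakov–Fernique inequality, the expected maximum does not decrease.

Rotate each block so that its part of $\mathbf g'$ points along the first axis. This preserves the law of $G$. Let $\theta_j$ be the first coordinate of $z$ in block $j$. After division by $N$, the term containing $\mathbf g'$ tends to $\sum_jd_j\sqrt{\alpha_j}\,\theta_j$.

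For fixed $\theta$, the first columns of the blocks and the vector $\mathbf g$ together act on $S$ as an independent Gaussian field of variance

$$v=\sum_jv_j\le b_0^2,\qquad v_j=d_j^2s_j^2+\lambda_j^2\theta_j^2.$$

The remaining coordinates of $\lambda z$ range over a subset of $Z(s')$, where $s_j'^2=s_j^2-v_j$. Concentration and a finite net in $\theta$ therefore give

$$\Psi_F(s;0)\le\max_\theta\Big[\Psi_F(\sqrt v\,g)-\sum_j\frac{v_j}{2w_j}+\sum_jd_j\sqrt{\alpha_j}\,\theta_j\Big].$$

Apply Lemma 3 and maximize over all real $\theta_j$. The right side is at most

$$\Psi_F(0)-\tfrac12\sum_j\kappa_jd_j^2\big(s_j^2-\hat s_j^2/\lambda_j^2\big).$$

Take $\lambda_j^2=\hat s_j/s_j$ if $s_j>\hat s_j$, and $\lambda_j=1$ otherwise. If $s_j>\hat s_j=0$, let $\lambda_j\to0$. ∎

By Lemma 4 and (4), every maximizer of $\Psi_F(\cdot\,;0)$ satisfies

$$s_j=0\ \text{ if }\alpha_j=0,\qquad|s|\le s_*.\tag{11}$$

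This is the only use of the first inequality in (4). Apply Lemma 2 with $F=f_\varepsilon$ and $X=0$. Part (b) and (11) give $m=u(h)\ge m_2$. Part (a) with $Y=\varepsilon$ then gives

$$\Psi_*:=\Psi_f(0)\ge\Psi_{f_\varepsilon}(0)+\varepsilon m_2.\tag{12}$$

**4. Binary patterns.** We keep finitely many patterns as external fields and replace the others by Gaussian ones. This device comes from [11, 12], and the interpolation is of the type used in [18]. Write $\boldsymbol\xi_i=(\xi_i^\mu)_\mu$.

**Lemma 5.** *Let $V$ be continuous on a nonempty compact set of pairs $(S,z)$ with $|z|\le b_0$ and $\|z\|_\infty\le\delta<1$. Replacing $\boldsymbol\xi_i$ by $\mathbf g_i$ changes*

$$\mathbb E\max\Big[V+\frac1N\sum_iS_i\,\boldsymbol\xi_i\cdot z\Big]$$

*by at most $e(\delta)=C\delta^{1/3}\log(3/\delta)$, where $C$ depends only on $A$ and $b_0$.*

*Proof.* Put $\beta=\delta^{-1/3}$. Divide the ball into at most $(3\beta)^M$ cells of diameter at most $2b_0/\beta$. For each $S$ and each cell keep one point with nearly the largest $V$. Replace the maximum by the free energy at inverse temperature $\beta$. These changes cost $O(\beta^{-1}\log3\beta)$.

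Interpolate the entries as $\sqrt t\,\xi_i^\mu+\sqrt{1-t}\,g_i^\mu$. As a function of one entry, $\langle S_iz_\mu\rangle$ has second derivative at most $6\beta^2\langle|z_\mu|^3\rangle$ in modulus. Shifting that entry by at most $2$ changes Gibbs probabilities by a factor at most $e^{4\beta\delta}$. Integrate by parts, exactly for the Gaussians and by Taylor's formula for the signs. The $t$-derivative of the free energy is then at most

$$Ce^{4\beta\delta}\beta^2\sum_\mu\mathbb E\langle|z_\mu|^3\rangle\le C\beta^2\delta b_0^2$$

in modulus. ∎

*Proof of Theorem 1.* Set

$$c_1=\tfrac12R(1-R\chi'),\qquad\rho_1=\min\Big\{\frac{a_0}{2R},\frac{\varepsilon(m_2-m_1)}{4R}\Big\},\qquad c_2=\min\Big\{c_1\rho_1^2,\frac{\varepsilon(m_2-m_1)}2\Big\},$$

and $\rho_0=2\rho_1$, $\Delta=c_2/10$. Choose $L$ so that $\delta=R\Lambda/\sqrt L<1$ satisfies $e(\delta)\le\Delta/2$. Choose $\ell$ large enough for (4) and for $R\Lambda^2/(2\ell)\le\Delta$. Rounding then changes $U$ by at most $\Delta$. We work on the event that the pattern matrix has norm at most $\Lambda\sqrt N$.

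*Upper bounds.* Let $I$ be a set of at most $L$ indices, and let $a\in\mathbb R^I$ with $|a|\le R\Lambda$. Define

$$W_F(I,a)=\max_{S,z}\Big[F(m)+\sum_{\mu\in I}a_\mu m_\mu+\sum_{\mu\notin I}z_\mu m_\mu-Q(z)\Big],$$

where $z$ vanishes on $I$, $|z|\le b_0$ and $\|z\|_\infty\le\delta$. Lemma 5, applied conditionally on the patterns in $I$, gives $\mathbb EW_F\le\Psi_F(Y_a)+\Delta/2+o(1)$.

The function $W_F$ is convex and $2b_0/\sqrt N$-Lipschitz in the pattern entries. Take a union bound over the polynomially many sets $I$ and a finite net of vectors $a$. With probability $1-e^{-cN}$,

$$W_F(I,a)\le\Psi_F(Y_a)+\Delta\quad\text{for all }I,a.\tag{13}$$

Given $S$, let $I$ index its $L$ largest overlaps. Take $a_\mu=Rm_\mu$ on $I$ and $z_\mu=r_\mu m_\mu$ off $I$. This $z$ is admissible, and $|a|=R\rho$. Therefore $F(m)+U\le W_F(I,a)-R\rho^2/2$. Lemma 3 with $F=f$, and the Lipschitz bound together with (12) for $F=f_\varepsilon$, give

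$$f(m)+U\le\Psi_*-c_1\rho^2+\Delta\qquad\text{if }R\rho\le a_0,\tag{14}$$

$$f(m)+U\le\Psi_*-\varepsilon(m_2-m)+R\rho+\Delta.\tag{15}$$

*A deep point.* Let $s$ maximize $\Psi_f(\cdot\,;0)$. By (11), a maximizing $z\in Z(s)$ of the Gaussian problem vanishes on blocks with $\alpha_j=0$. On each other block it can be taken uniform on a sphere of growing dimension, by rotation invariance. So $\|z\|_\infty\to0$ in probability, and the restriction $\|z\|_\infty\le\delta'$ costs nothing in the limit, for any fixed $\delta'>0$.

Choose $\delta'\le\delta$ with $e(\delta')\le\Delta/2$ and $\delta'\sqrt L\Lambda\le\Delta$. By Lemma 5 and concentration, with probability $1-e^{-cN}$ the binary model has a pair $(S,z)$ with $|z|\le b_0$, $\|z\|_\infty\le\delta'$ and

$$f(m)+U\ge f(m)+\sum_\mu z_\mu m_\mu-Q(z)\ge\Psi_*-\Delta.\tag{16}$$

Let $I$ index the $L$ largest overlaps of this $S$. Setting $z$ to zero on $I$ loses at most $\Delta$. Take $a$ of length $R\rho_1$ parallel to $(m_\mu)_{\mu\in I}$. Then (13) and Lemma 3 give

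$$R\rho_1\rho\le\tfrac12\chi'R^2\rho_1^2+3\Delta.$$

Since $R\chi'<1$ and $\Delta\le R\rho_1^2/20$, we get $\rho\le\rho_1$. Comparing (15) with (16) now gives $m>m_1$. Thus $S$ lies in the set $B$ named in the theorem.

*The boundary.* On $B$ we have $f(m)=rm^2/2$. Also (14) applies throughout $B$; in the case of the ball this is because $\rho\le\Lambda$.

One flip changes $\rho$ by at most $2\sqrt L/N$. So a point of $\partial B$ has either $\rho\ge\rho_1$, or $\rho<\rho_1$ and $m<m_1+2/N$. By (14) in the first case and (15) in the second, $f(m)+U\le\Psi_*-c_2+\Delta$ there. Comparing with (16) and undoing the rounding, we find that $B$ has depth at least $2(c_2-3\Delta)>c_2$. ∎

**5. The Hopfield model.** For $r_\mu\equiv1$, condition (2) can be met whenever $\alpha<\gamma^2(\varphi-1)^2$. The right side has its maximum $\alpha_{RS}$ at $y_c\approx1.511$, where $\varphi\approx5.568>\pi/2$ [1]. A union bound over $k$ shows that, for every $\alpha<\alpha_{RS}$, all the patterns simultaneously are centres of Hamming balls that are wells. Throughout each ball the overlap exceeds $\operatorname{erf}y_c\approx0.967$.

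## III. One Differing Pattern: Beyond the Critical Loads

**1. Statement.** Let $r_1=\tau>0$ and $r_2=\dots=r_M=1$. The critical loads found in [1], for the first pattern and for the others, are

$$\alpha^{(1)}(\tau)=\sup_{y>0,\ \tau\varphi>1}\gamma^2(\tau\varphi-1)^2,\qquad\alpha^{(2)}(\tau)=\sup_{y>0,\ \varphi>\tau}\gamma^2(\varphi-1)^2.$$

For $\tau\ge3$ the first equals $2(\tau-1)^2/\pi$. The second equals $\alpha_{RS}$ up to $\tau\approx5.568$ and then decreases. Theorem 1 gives wells below both curves. We now show that neither curve marks the loss of memory.

**Theorem 2.** *For every $\tau>0$ there are $\epsilon,y_1,y_2>0$ such that the following holds. If $M/N\to\alpha$, then for some $c>0$ and all large $N$, with probability at least $1-e^{-cN}$:*

*(a) if $\alpha<\alpha^{(1)}(\tau)+\epsilon$, a Hamming ball around $\xi^1$ contained in $\{m_1(S)>\operatorname{erf}y_1\}$ is a well of depth $c$;*

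*(b) if $\alpha<\alpha^{(2)}(\tau)+\epsilon$, then for every $k\ge2$ there is a well of depth $c$ contained in $\{m_k(S)>\operatorname{erf}y_2\}$.*

*If the supremum defining $\alpha^{(i)}$ is attained, $y_i$ can be taken to be its maximizer. In particular, the conclusion of Section II.5 holds for all $\alpha<\alpha_{RS}+\epsilon$.*

**2. Strict bound on the noise.** We need to know that the replica-symmetric ground-state energy in a field is not attained. A related statement, for zero field and positive temperature, is given in [13]. Our argument adapts Guerra's interpolation [19].

**Lemma 6.** *Let $G$ be an $N\times n$ standard Gaussian matrix with $n/N\to\alpha$. There is $\delta_0>0$, uniform for $\alpha$ in a compact subset of $(0,\infty)$ and $t$ in a compact subset of $[0,\infty)$, such that*

$$\limsup_N\frac1N\mathbb E\max_S\Big[|G^{\mathsf T}S|+t\sum_iS_i\Big]\le\sqrt\alpha+\mathbb E|t+g|-\delta_0.$$

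*Proof.* Let $0<\kappa<1$. Define $\nu(\theta)$ on $[0,1]$ by $\nu(1)=0$, with slope $-1$ on $[0,\frac12]$ and slope $\kappa-1$ on $[\frac12,1]$. With independent standard Gaussians $\mathbf g'\in\mathbb R^n$ and $g_i$, put

$$v(S)=\sqrt\theta\,G^{\mathsf T}S+\sqrt{(1-\theta)N}\,\mathbf g',\qquad x_i=t+\sqrt{\nu(\theta)}\,g_i,\qquad H(S)=|v(S)|+x\cdot S.$$

Let $P(\theta)=(\beta N)^{-1}\mathbb E\log\sum_Se^{\beta H(S)}$. For two configurations, let $q=S\cdot S'/N$, and let $p$ be the cosine of the angle between $v=v(S)$ and $v'=v(S')$.

Each coordinate of $v$ has covariance $N(\theta q+1-\theta)$, which does not depend on $\theta$ when $S=S'$. Gaussian integration by parts therefore gives

$$P'(\theta)=\frac\beta2\,\mathbb E\big\langle(1-q)(p+\nu'(\theta))\big\rangle.\tag{17}$$

This is nonpositive for $\theta<\frac12$. For $\theta\ge\frac12$ we claim that, for large $\beta$ and outside an event of vanishing probability under $\mathbb E\langle\cdot\rangle$,

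$$1-p\ge c_3(1-q)-C/\beta^2,\tag{18}$$

where $c_3,C>0$ do not depend on $\beta,\kappa,\theta$.

For small $\epsilon_0>0$, union bounds show that the following hold with probability $1-e^{-cN}$:

* $|v(S)|\le CN$ for all $S$;
* $|G^{\mathsf T}e|^2\ge n|e|^2/2$ for all $e\in\{0,\pm1\}^N$ with at most $\epsilon_0N$ nonzero entries;
* $\sum_{i\in K}x_i^2\le n/16$ whenever $|K|\le\epsilon_0N$.

Suppose $S,S'$ differ at $d\le\epsilon_0N$ sites. Then $|v-v'|^2\ge nd$, and by the Cauchy–Schwarz inequality

$$(|v|-|v'|)^2\le2(H(S)-H(S'))^2+nd/2.$$

The identity $|v-v'|^2=(|v|-|v'|)^2+2|v||v'|(1-p)$ yields

$$nd/2\le2(H(S)-H(S'))^2+2|v||v'|(1-p).\tag{19}$$

Except on a set of Gibbs probability at most $(2/e)^N$, $H$ is within $N/\beta$ of its maximum. For two such configurations with $d\le\epsilon_0N$, (19) gives (18), since $1-q=2d/N$.

Now let two such configurations have $d>\epsilon_0N$. The affine function $l(\sigma)=v\cdot v(\sigma)/|v|+x\cdot\sigma$ satisfies $l\le H$ and $l(S)=H(S)$. Moreover,

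$$l(S')\ge H(S)-N/\beta-CN(1-p).$$

Among the $d$ differing sites, flip in $S$ the $\lfloor\epsilon_0N\rfloor$ that lower $l$ least. The resulting $S''$ obeys the same lower bound on $l$. Put $\Theta=2/\beta+C(1-p)$. Then $|H(S)-H(S'')|\le\Theta N$, and

$$|v''|(1-p'')=H(S'')-l(S'')\le\Theta N,$$

where $v''=v(S'')$ and $p''$ refers to the pair $S,S''$. Applying (19) to this pair gives $\alpha\epsilon_0/2\le2\Theta^2+2C\Theta+o(1)$. For large $\beta$, this bounds $1-p$ below by a positive constant. So (18) holds in this case too.

Insert (18) in (17) and maximize over $1-q$. This gives

$$P(1)\le P(0)+\frac{\beta(\kappa+C/\beta^2)^2}{16c_3}+o(1).$$

At $\theta=0$ the spins decouple and $\nu(0)=1-\kappa/2$. The derivative of $\mathbb E|t+\sqrt\nu g|$ in $\nu$ is bounded below on $[\frac12,1]$, and $\beta^{-1}\mathbb E\log(1+e^{-2\beta|x_1|})=O(\beta^{-2})$. Hence, for some $c_4>0$,

$$P(0)\le\sqrt\alpha+\mathbb E|t+g|-c_4\kappa+C/\beta^2+o(1).$$

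For $\kappa=8c_3c_4/\beta$ the corrections add up to $-4c_3c_4^2/\beta+O(\beta^{-2})$, which is negative for a fixed large $\beta$. Since $P(1)$ bounds the normalized expected maximum from above, the lemma follows. ∎

**3. Proof of Theorem 2.** Take $(r,R)=(\tau,1)$ for $k=1$, and $(r,R)=(1,\max\{1,\tau\})$ for $k\ge2$. Let $\alpha^\circ$ be the corresponding critical load.

Since $\gamma(r\varphi-1)\to0$ as $y\to\infty$, only $y\le y_{\max}$ matter in the supremum. Let $\delta_0\le\sqrt{\alpha^\circ}/2$ be given by Lemma 6 for loads in $[\alpha^\circ/2,2\alpha^\circ]$ and $t\le\sqrt2\,y_{\max}$. Choose $y\le y_{\max}$ with

$$r\varphi(y)>R,\qquad\gamma(r\varphi-1)>\sqrt{\alpha^\circ}-\delta_0/2,$$

taking the maximizer if there is one. Theorem 1 with this $y$ covers $\alpha\le\alpha^\circ/2$.

Now let $\alpha^\circ/2<\alpha<(\sqrt{\alpha^\circ}+\delta_0/2)^2$. Then

$$s_*:=\sqrt\alpha+\gamma-\delta_0<r\gamma\varphi.$$

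Choose $r'$ so that $s_*<r'\gamma\varphi$ as well, and repeat Section II with this $s_*$. No rounding is needed. Only (11) requires a new proof.

The block of weight $\tau\ne1$, if present, has $\alpha_j=0$, so its radius vanishes by Lemma 4. For the block of unit weights apply Lemma 6 with $t=\sqrt2\,y$, for which $\mathbb E|t+g|=tm_0+\gamma$. With probability tending to one,

$$|G^{\mathsf T}S|/N\le s_*+o(1)\qquad\text{whenever }m(S)\ge m_0.$$

At radius $s$, the quantity maximized in (6) is $F(m)+s|G^{\mathsf T}S|/N-s^2/2$. By (5), configurations with $m<m_0$ stay strictly below $F(1)\le\Psi_F(0)$. For the others, replacing $s>s_*$ by $s_*$ gains at least $(s-s_*)^2/2-o(1)$. So no $s>s_*$ is a maximizer, and (11) holds. A union bound over $k$ completes (b).

To obtain a Hamming ball in (a), we need $\tau\varphi(y)>\pi/2$. This is clear for $\tau>\pi/2$. For $\tau\le\pi/2$ the supremum is attained at a point where $\tau(\varphi-1)=2y^2$. If $2y^2\le2$, the series $\varphi=\sum_{n\ge0}(2y^2)^n/(2n+1)!!$ gives

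$$\frac{\varphi-1}{2y^2}<0.52<\frac1\tau,$$

a contradiction. Hence $\tau\varphi=\tau+2y^2>2$. ∎

## IV. Discussion and Conclusions

The principal equation is a one-sided law. To the right of its last pole, wherever its left side is below its right side by a fixed margin, a well exists and its overlap exceeds $\operatorname{erf}y$. This holds for every profile of bounded nonnegative weights, including isolated heavy patterns. The rule of [1, 2] that selects the rightmost root corresponds to the hypothesis $r_k\varphi>R$, which says that the susceptibility is too small for any other pattern to condense.

With one differing weight, the equation underestimates the critical load for every $\tau$, both for the distinguished pattern and for the others. At $\tau=1$ this proves that the capacity exceeds $\alpha_{RS}$, as predicted in [5, 14].

Several questions remain. We have not evaluated the excess $\epsilon$, so the numerical value $0.138198$ is not established, and we prove no upper bound on the capacity. A well traps descent dynamics started in it below the level of its boundary, but we do not claim that the pattern itself lies below that level. Negative weights, which can occur in quasi-Hebbian expansions of general matrices, are not covered.
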